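\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\MM}{\mathbb M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\bb}{\mathfrak b}
\newcommand{\ba}{\mathbf a}
\newcommand{\be}{\mathbf e}
\newcommand{\bt}{\mathbf t}
\newcommand{\one}{\mathbf 1}
\newcommand{\rig}{\mathrm{rig}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GK}{GKdim}
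\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Fit}{Fit}
\DeclareMathOperator{\diag}{diag}

\title{Finite length for $\mathrm U(2,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K/\Q_p$ be a finite extension of degree $d$, and let $\mathrm U(2,1)$ be the quasi-split unitary group attached to a quadratic field extension of $K$. We prove that the representations of $\mathrm U(2,1)(K)$ on the mod $p$ Hecke eigenspaces of a definite unitary group have finite length, and that their constituents have Gelfand--Kirillov dimension $0$, $2d$ or $3d$. Nothing is assumed about $p$, the ramification, the level or the Galois representation. The same conclusions hold for reductions of admissible unitary Banach representations with central and infinitesimal characters.
\end{abstract}

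\tableofcontents

\section{Introduction}
\subsection{Main results}

Let $p$ be a prime, $F$ a CM field with maximal totally real subfield $F^+$, and $\mathbf G$ the unitary group of a totally definite hermitian space of dimension $3$ over $F$. Let $v\mid p$ be a place of $F^+$ which does \emph{not} split in $F$, and put
\[
K=F^+_v,\qquad E=F_v,\qquad d=[K:\Q_p].
\]
Then $\mathbf G(K)$ is the quasi-split group $\mathrm U(2,1)(K)$ attached to $E/K$. For a compact open subgroup $U^v\subseteq\mathbf G(\mathbb A_{F^+}^{\infty,v})$ and a finite field $\F$ of characteristic $p$, let $S(U^v,\F)$ be the space of locally constant $\F$-valued functions on $\mathbf G(F^+)\backslash\mathbf G(\mathbb A_{F^+}^\infty)/U^v$. It carries commuting actions of $\mathbf G(K)$ and of the Hecke operators at almost all split places. A maximal ideal $\m$ of the Hecke algebra cuts out an admissible smooth representation
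\begin{equation}\label{eq:pi}
\pi(\m)=S(U^v,\F)[\m]
\end{equation}
of $\mathrm U(2,1)(K)$. A mod $p$ Langlands correspondence for this group should describe these representations, and the first question is whether they have finite length.

For $\GL_2(K)$ with $K$ unramified, Breuil, Herzig, Hu, Morra and Schraen \cite{BHHMS} proved finite length under genericity and multiplicity one assumptions. Bertoletti \cite{Be1,Be2} removed the second assumption. More recently, Sorgdrager \cite{So1,So2} showed that the Casimir operator constrains the graded module of a mod $p$ eigenspace, and Zhao \cite{Zh} deduced that every infinite-dimensional subquotient has Gelfand--Kirillov dimension $d$. From this, Dotto, Le, Le~Hung and Morra \cite{DLLM} obtained finite length for $\GL_2(K)$, for all $K$, odd $p$ and non-Eisenstein $\m$.

The argument of \cite{DLLM} counts constituents with an additive invariant that vanishes only on finite-dimensional representations (see also \cite{Ti}). For $\mathrm U(2,1)$ there is a nilpotent orbit between the zero and the regular orbit, and one must allow for infinite-dimensional constituents which are smaller than $\pi(\m)$. The multiplicity of $\pi(\m)$ gives no bound on their number. We use a different method, which treats constituents of all sizes together.

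\begin{thm}\label{thm:global}
For every $U^v$ and every $\m$, the representation $\pi(\m)$ has finite length, even after restriction to $\mathrm{SU}(2,1)(K)$. Each of its nonzero subquotients has Gelfand--Kirillov dimension $0$, $2d$ or $3d$.
\end{thm}

In particular $p$ may be $2$, both $K/\Q_p$ and $E/K$ may be ramified, and $\m$ may be Eisenstein. The three numbers are half the dimensions over $\Q_p$ of the nilpotent orbits.

Theorem~\ref{thm:global} follows from a local statement. Put $G=\mathrm{SU}(2,1)(K)$. Hypothesis (H) of Section~\ref{sec:hyp} says that the dual of a representation is the special fibre of a $p$-torsion-free family with an infinitesimal character.

\begin{thm}\label{thm:local}
An admissible smooth representation of $G$ over $\F$ which satisfies \textup{(H)} has finite length. Each of its nonzero subquotients has Gelfand--Kirillov dimension $0$, $2d$ or $3d$.
\end{thm}

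Dospinescu, Pa\v sk\=unas and Schraen ask in \cite[\S1.2]{DPS} whether admissible Banach representations with an infinitesimal character have finite length. For unitary representations of $G$ we get a stronger conclusion.

\begin{corollary}\label{cor:banach}
Let $\Pi$ be an admissible unitary Banach representation of $G$ over a finite extension of $\Q_p$, whose locally $\Q_p$-analytic vectors have an infinitesimal character. Then the reduction of its unit ball has finite length. In particular, $\Pi$ has finite topological length.
\end{corollary}

The same holds for representations of $\mathrm U(2,1)(K)$ with a central character, by restriction. Up to isogeny and restriction of scalars, $\mathrm{SL}_2$ and $\mathrm{SU}(2,1)$ are the only quasi-split semisimple groups of relative rank one, so our results treat the family not covered by \cite{DLLM}. The analogous statement fails for the units of a quaternion division algebra, as recalled in \emph{loc.\ cit.} Our proof gives no explicit bound on the length, and we prove no finite length result in higher rank.

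\subsection{Outline of the article}

Suppose that $\pi$ has infinite length. Then some subquotient of $\pi$, of dimension $D$ say, is an increasing union of subrepresentations of dimension at most $D-1$. The invariants of such a subrepresentation under the $n$th congruence subgroup grow like $p^{Dn}$ for a long time, and then slow down. At the level where this happens one sees growth with a \emph{non-integral} exponent $\kappa<D$. We prove that $D\le3d$, and that a positive growth exponent is either $2d$ or at least $3d$.

In Section~\ref{sec:support} we attach to $\pi$ a support, whose points are sections of $\mathrm{Lie}(G)\otimes\cO(1)$ on the Fargues--Fontaine curve. Under (H) these sections are nilpotent. The idea of passing from an infinitesimal character to a constraint mod $p$ is taken from \cite{So1,So2}. A count of parameters on the curve then gives $D\le3d$.

In Section~\ref{sec:growth} we compare the invariants of $\pi$ under the subgroups attached to different lattices. The model is the argument of M\oe glin and Waldspurger \cite{MW} for complex representations, where one decomposes under characters of a lattice and counts their conjugates. In characteristic $p$ there is no such decomposition. Its replacement is Proposition~\ref{prop:interp}, an interpolation statement for characters with values in a valued field. It was suggested by the theorem of Fresnel and de~Mathan \cite{FM} and by Arsovski's proof of the $p$-adic Kakeya conjecture \cite{Ar}. The restriction on $\kappa$ follows from a few linear inequalities.

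In Section~\ref{sec:global} we check (H) for \eqref{eq:pi}, using \cite{DPS} and \cite{PQ}.

\section{Preliminaries}

We regard representations over $\F$ as representations over $\F_p$. It suffices to prove Theorem~\ref{thm:local} in that setting.

\subsection{The group and its lattices}\label{sec:lattices}

Realise $G$ by means of the form $x_1\bar y_3+x_2\bar y_2+x_3\bar y_1$ on $E^3$. Its Lie algebra $\g$ is a simple Lie algebra over $\Q_p$, of dimension $N=8d$. We identify $\g$ with its dual by the form $\mathrm{Tr}_{K/\Q_p}\mathrm{tr}(XY)$.

Let $t=\diag(p,1,p^{-1})$, and let $\g_i$ be the $p^i$-eigenspace of $\Ad(t)$. The spaces $\g_2,\g_1,\g_0,\g_{-1},\g_{-2}$ have dimensions $d,2d,2d,2d,d$. The antidiagonal matrix $w\in G$ with entries $1,-1,1$ exchanges $\g_i$ and $\g_{-i}$.

\begin{lemma}\label{lem:brackets}
Let $(b,c,r)$ be one of the triples
\begin{equation}\label{eq:triples}
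(2,2,d),\quad(1,2,2d),\quad(2,1,d),\quad(1,1,2d),\quad(-1,1,d).
\end{equation}
Then $\g_c$ is a direct sum of at most two subspaces $Z$ with the following property. There are subspaces $U\subseteq\g_b$ and $Y\subseteq\g_{c-b}$, with $\dim_{\Q_p}U=r$, such that the bracket $U\times Y\to Z$ is isomorphic to the scalar product $(K')^q\times(K')^q\to K'$, where $K'\in\{K,E\}$ and $q\le2$.
\end{lemma}

\begin{proof}
Write $\mathsf e_{ij}$ for the matrix units. The spaces $\g_0,\g_1,\g_{-1}$ consist of the elements
\[
h(a)=\diag(a,\bar a-a,-\bar a),\qquad n(x)=x\mathsf e_{12}-\bar x\mathsf e_{23},\qquad n^-(y)=y\mathsf e_{21}-\bar y\mathsf e_{32}
\]
with $a,x,y\in E$, and $\g_2$ consists of the $z\mathsf e_{13}$ with $z+\bar z=0$. We have
\begin{align*}
[h(a),z\mathsf e_{13}]&=(a+\bar a)z\mathsf e_{13},&[n(x),n(y)]&=(\bar xy-x\bar y)\mathsf e_{13},\\
[z\mathsf e_{13},n^-(y)]&=n(-z\bar y),&[h(a),n(x)]&=n((2a-\bar a)x).
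\end{align*}
For the first triple take $Y=h(K)$. For the second and fourth take the full spaces, noting that $a\mapsto2a-\bar a$ is bijective. For the third and fifth, split $\g_{-1}$ into two $K$-lines.
\end{proof}

Put $L=p^2(\g\cap\mathrm M_3(\cO_E))$ and $L_i=L\cap\g_i$. The lattice $L=\bigoplus L_i$ is stable under $w$, and under $\mathrm{ad}(X)^k/k!$ for $X\in L$. The group $H=\exp L$ is uniform. Put $H_n=\exp(p^nL)$ and $\Lambda=\F_p[\![H]\!]$, with maximal ideal $\m_\Lambda$. Fix a basis $X_1,\dots,X_N$ of $L$. Then $\gr\Lambda$ is the polynomial ring on the symbols $x_i$ of the elements $\exp(X_i)-1$ \cite[Theorem~7.24]{DDMS}, and
\begin{equation}\label{eq:sandwich}
\m_\Lambda^{Np^n}\subseteq\ker(\Lambda\to\F_p[H/H_n])\subseteq\m_\Lambda^{p^n}.
\end{equation}
If $\pi\ne0$ is admissible, its dual $\pi^\vee$ is finitely generated over $\Lambda$, and $\GK\pi$ is the Krull dimension of $\gr\pi^\vee$. By \eqref{eq:sandwich}, $\dim\pi^{H_n}$ lies between two positive multiples of $p^{n\GK\pi}$. The Hilbert--Samuel multiplicity in a given dimension is additive on modules of at most that dimension.

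We index tuples as $\ba=(a_2,a_1,a_0,a_{-1},a_{-2})$. We write $\be_i$ for the standard basis, $\ba+s$ for the result of adding the scalar $s$ to every entry, and $\bt=(2,1,0,-1,-2)$. For integral $\ba$ put $L(\ba)=\bigoplus p^{a_i}L_i$. When the $a_i$ and $\ell$ are nonnegative, put
\[
\pi(\ba)=\bigcap_i\pi^{\exp(p^{a_i}L_i)},\qquad
\pi(\ba)_{c,\ell}=\pi(\ba)\big/\bigl(\pi(\ba)\cap\pi^{\exp(p^\ell L_c)}\bigr).
\]
Fix $\ba\in\Z^5$ and a lattice $L'\supseteq L(\ba)$. For large $n$, the Campbell--Hausdorff formula shows that $\pi(\ba+n)$ is the space of invariants of the uniform group $\exp(p^nL(\ba))$, and that
\begin{equation}\label{eq:abelian}
X\mapsto\exp(p^nX)\ \text{ defines an action of the additive group $L'/L(\ba)$ on $\pi(\ba+n)$.}
\end{equation}
How large $n$ must be depends on $\ba$ and $L'$, but not on $\pi$.

\subsection{The Fargues--Fontaine curve}\label{sec:curve}

The letter $C$ denotes an algebraically closed field of characteristic $p$, complete for a nontrivial real valuation $v$. Let $K'/\Q_p$ be finite. We use the following facts, for which see \cite{FF} and \cite[Chapter~II]{FS}.

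\begin{enumerate}[(F1)]
\item Let $B_C$ be the Fargues--Fontaine ring. It is a domain containing $W(\cO_C)[1/p]$. Its topology is defined by the Gauss valuations $v_\tau(\sum p^j[y_j])=\min_j(v(y_j)+j\tau)$, $\tau>0$, each of which is finite on $B_C\setminus\{0\}$. The map $y\mapsto\log[y]$ is an isomorphism $1+\m_C\to B_C^{\varphi=p}$.
\item The curve $X_{C,K'}=X_{C,\Q_p}\otimes K'$ is a connected Dedekind scheme. Its closed points have degree one, and their residue fields are untilts of $C$. Line bundles are classified by their degree, and $K'\otimes B_C^{\varphi=p}=H^0(\cO([K':\Q_p]))$. We have $H^0(\cO)=K'$, while $H^0(\cO(m))=0$ if and only if $m<0$, and $H^1(\cO(m))=0$ for $m\ge0$. Coherent sheaves have no $H^2$. Every vector bundle is a direct sum of the standard stable bundles $\cO(\mu)$, $\mu\in\Q$.
\item The descriptions of $H^0(\cO([K':\Q_p]))$ and of $H^0(\cO)$ also hold over a perfectoid base: these are the sheaves $K'\otimes_{\Q_p}(1+\cO^{\circ\circ})$ and $\underline{K'}$.
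\item The zero locus of an ideal in an affinoid perfectoid space $\mathrm{Spa}(S,S^+)$ is represented by an affinoid perfectoid space $\mathrm{Spa}(S_1,S_1^+)$. The map $S^+\to S_1^+$ and its tilt are almost surjective \cite[Theorem~7.4 and Remark~7.5]{BS}.
\end{enumerate}

\subsection{The main hypothesis}\label{sec:hyp}

Let $Z(\g)$ be the centre of the enveloping algebra of $\g$ over $\Q_p$, and let $D(H)$ be the algebra of locally analytic distributions. For a complete noetherian local $\Z_p$-algebra $A$ with finite residue field, let $A^{\rig}$ be the ring of functions on the rigid generic fibre of $\mathrm{Spf}A$. We consider the following condition on an admissible smooth representation $\pi$ of $G$.

\begin{enumerate}
\item[(H)] There are such a ring $A$, a finitely generated $p$-torsion-free $A[\![H]\!]$-module $\MM$, and a homomorphism $\chi\colon Z(\g)\to A^{\rig}$, such that $\pi^\vee\cong\MM/\m_A\MM$ as $\Lambda$-modules, and $z-\chi(z)$ kills $(A^{\rig}\widehat\otimes D(H))\otimes_{A[\![H]\!]}\MM$ for every $z\in Z(\g)$.
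\end{enumerate}

We do not ask that $\MM$ be flat over $A$, or that $G$ act on it.

\section{On the support of $\pi$}\label{sec:support}

\subsection{Nilpotent representations}

Let $\pi\ne0$ be admissible and put $M=\pi^\vee$. For $a\in\Lambda$ put
\[
\ord(a)=\sup\{r: a\,\m_\Lambda^jM\subseteq\m_\Lambda^{j+r}M\text{ for all }j\ge0\}.
\]
Let $\F_p[\g]$ be the group algebra of the abstract additive group $\g$, with basis $(\delta_X)$. It is a perfect ring. For $f=\sum c_X\delta_X$ and large $n$, put $f^{(n)}=\sum c_X\exp(p^nX)$, and define
\[
\nu(f)=\liminf_{n\to\infty}p^{-n}\ord(f^{(n)})\in[0,\infty].
\]
The element $(ff')^{(n)}-f^{(n)}f'^{(n)}$ vanishes in the group algebra of $H/H_{2n-O(1)}$. So by \eqref{eq:sandwich}, $p^{-\nu}$ is a submultiplicative ultrametric seminorm, and $\nu(\delta_X-1)\ge1$ for $X\in L$. Since $(f^p)^{(n)}=f^{(n+1)}$, we have $\nu(f^p)=p\,\nu(f)$. Thus this seminorm equals its spectral seminorm.

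\begin{definition}
The \emph{support} of $\pi$ consists of the characters $\xi\colon\g\to1+\m_C$, for varying $C$, such that $v(\xi(f))\ge\nu(f)$ for all $f\in\F_p[\g]$. Such a $\xi$ is continuous, so it gives an element $\log[\xi]\in\g\otimes B_C^{\varphi=p}$. We call $\pi$ \emph{nilpotent} if, for every $\xi$ in its support, all homogeneous invariant polynomials of positive degree vanish at $\log[\xi]$.
\end{definition}

Every point of the Berkovich spectrum of $p^{-\nu}$ comes from such a $\xi$. By \cite[Theorems~1.2.1 and 1.3.1]{Bk}, this spectrum is compact and
\begin{equation}\label{eq:max}
\nu(f)=\min_\xi v(\xi(f)).
\end{equation}
By the Artin--Rees lemma, passing to a subquotient of $\pi$ can only increase $\nu$. Hence \emph{nonzero subquotients of nilpotent representations are nilpotent.}

\begin{lemma}\label{lem:AR}
Let $P$ be a $p$-torsion-free abelian group with a decreasing filtration $(P^j)_{j\in\Z}$ such that $pP\cap P^{j+c}\subseteq pP^j$ for all $j$. For $\rho\ge c$ we have, inside $P[1/p]$,
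\[
P\cap\sum_{i\ge1}p^{-i}P^{j+\rho i}\subseteq P^{j+\rho-c}.
\]
\end{lemma}

\begin{proof}
Suppose $\sum_{i=1}^kp^{-i}y_i\in P$ with $y_i\in P^{j+\rho i}$. Then $y_k\in pP$, so $y_k/p\in P^{j+\rho k-c}$. If $k=1$ we are done. Otherwise absorb $y_k/p$ into $y_{k-1}$ and use induction.
\end{proof}

\begin{prop}\label{prop:nilp}
If $\pi\ne0$ satisfies \textup{(H)}, then it is nilpotent.
\end{prop}

\begin{proof}
\textbf{Step 1.} We pass to a module on which $\chi$ is bounded.

By Artin--Rees, Lemma~\ref{lem:AR} applies to the filtration $\m_A^j\MM$, for some $c$. Here and below, nonpositive powers of an ideal are the unit ideal. Put
\[
A'=A[\m_A^{c+1}/p],\qquad \MM'=A'\MM=\sum_{i\ge0}p^{-i}\m_A^{(c+1)i}\MM.
\]
By the lemma, the sum of the terms with $i\ge1$ meets $\MM$ inside $\m_A\MM$. So $\MM\to M$ extends to an $A[\![H]\!]$-linear surjection $\MM'\to M$.

\medskip\noindent\textbf{Step 2.} We define seminorms in characteristic $0$ and compare them with $\nu$.

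Let $\n$ be the maximal ideal of $A[\![H]\!]$. This ring is $\n$-adically complete with commutative noetherian graded ring, so its Rees ring is noetherian \cite[\S II.2]{LvO}. The module $\MM'$ is finitely generated over a polynomial ring in finitely many central variables over $A[\![H]\!]$. Hence Lemma~\ref{lem:AR} also applies to the filtration $\n^j\MM'$. For a large integer $\rho$, put $F_\rho^j=\sum_{i\in\Z}p^i\n^{j-\rho i}\MM'$. The lemma gives
\begin{equation}\label{eq:strict}
F^j_\rho\cap\MM'=\sum_{i\ge0}p^i\n^{j-\rho i}\MM'.
\end{equation}
Let $\MM_\rho$ be the separated completion of $\MM[1/p]$ for this filtration. It is a $\Q_p$-Banach space. For an operator $a$ on it, let $\ord_\rho(a)$ be the supremum of the amounts by which $a$ raises the filtration. Then $\ord_\rho(pa)=\ord_\rho(a)+\rho$.

For $a\in\Z_p[H]$, we have $\ord_\rho(a)\ge r$ if and only if $a\n^j\MM'\subseteq F^{j+r}_\rho\cap\MM'$ for all $j$. So \eqref{eq:strict} and Step~1 show that $\ord_\rho(a)$ is nondecreasing in $\rho$ and at most $\ord(\bar a)$, where the bar denotes reduction mod $p$.

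For real $\tau\ge1$ and $f\in\Q_p[\g]$ put
\[
\nu_\tau(f)=\liminf_np^{-n}\ord_{\lceil\tau p^n\rceil}(f^{(n)}).
\]
For $\gamma\in H$ the binomial formula gives
\begin{equation}\label{eq:binom}
\ord_\rho(\gamma^{p^m}-1)\ge\min_{0\le i\le m}(i\rho+p^{m-i}).
\end{equation}
Taking $m=2n-O(1)$, we see as before that $p^{-\nu_\tau}$ is a submultiplicative seminorm. We have $\nu_\tau(pf)=\nu_\tau(f)+\tau$, and $\nu_\tau\ge0$ on $\Z_p[\g]$. So $\nu_\tau$ extends to $\mathcal W[1/p]$, where $\mathcal W=W(\F_p[\g])$ is the $p$-adic completion of $\Z_p[\g]$. For $f\in\mathcal W$, the number $\nu_\tau(f)$ is nondecreasing in $\tau$ and at most $\nu(\bar f)$. Shifting $n$ by one gives $\nu_{p\tau}(\varphi f)=p\,\nu_\tau(f)$, where $\varphi(\delta_X)=\delta_{pX}$.

Put $\nu^{\rm sp}_\tau(f)=\lim\nu_\tau(f^k)/k$. A Teichm\"uller lift satisfies $\varphi[f]=[f]^p$, so $\nu^{\rm sp}_{p\tau}([f])=\nu^{\rm sp}_\tau([f])$. By monotonicity, $\nu^{\rm sp}_\tau([f])$ is therefore independent of $\tau$. It is at most $\nu(f)$.

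Now let $f=\sum p^j[f_j]\in\mathcal W[1/p]$. For $\tau$ outside a countable set, the finite numbers among the $\nu_\tau^{\rm sp}([f_j])+j\tau$ are distinct, and their minimum is then $\nu^{\rm sp}_\tau(f)$. For such $\tau$ and any $\xi$ in the support, the image $\xi(f)=\sum p^j[\xi(f_j)]$ of $f$ in $B_C$ satisfies
\begin{equation}\label{eq:gauss}
v_\tau(\xi(f))\ge\min_j(\nu(f_j)+j\tau)\ge\nu^{\rm sp}_\tau(f)\ge\nu_\tau(f).
\end{equation}

\medskip\noindent\textbf{Step 3.} We use the infinitesimal character.

Let $P(X_1,\dots,X_N)\in\mathrm{Sym}^k\g$ be invariant, with $k\ge1$, and let $z\in Z(\g)$ be its symmetrisation. The ideal $\n$ raises the filtration of $\MM_\rho$, and $A'$ preserves it. So $D(H)$ and $\widehat{A'}[1/p]$ act continuously on $\MM_\rho$, where $\widehat{A'}$ is the $p$-adic completion. By (H) and density, $z$ acts as the image of $\chi(z)$ in $\widehat{A'}[1/p]$. Hence there is a constant $c_1$, independent of $\rho$, with
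\begin{equation}\label{eq:bounded}
\ord_\rho(z)\ge-c_1\rho.
\end{equation}

Let $P_m\in\Q_p[\g]$ be obtained by substituting $p^{-m}(\delta_{p^mX_i}-1)$ for $X_i$ in $P$. We claim that $\nu_\tau(P_m)\to\infty$ for each $\tau$. Take $\rho=\lceil\tau p^n\rceil$ and measure operators by $p^{-n}\ord_\rho$. By \eqref{eq:binom}, $b_i=\exp(p^nX_i)-1$ has valuation at least $1$, while $p$ has valuation between $\tau$ and $\tau+1$. Thus the operators $p^nX_i=\log(1+b_i)$ are bounded, and $p^{-m}((1+b_i)^{p^m}-1)$ converges to $p^nX_i$, both uniformly in $n$. The symmetrised polynomial $P$ in these approximations therefore converges to $p^{kn}z$, uniformly in $n$. For fixed $m$, its difference with $P_m^{(n)}$ has valuation tending to $\infty$ with $n$. So does $p^{kn}z$, by \eqref{eq:bounded}. This proves the claim.

Choose $\tau$ such that \eqref{eq:gauss} holds for all the $P_m$. In $B_C$ we have $\xi(P_m)\to P(\log[\xi])$. Hence $v_\tau(P(\log[\xi]))=\infty$, and $P(\log[\xi])=0$ by (F1).
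\end{proof}

\subsection{Two consequences of nilpotence}

The first consequence is that a vector which is fixed by a large unipotent subgroup gains invariance under the torus. It relies on $G$ being quasi-split.

\begin{lemma}\label{lem:torus}
Let $\pi$ be nilpotent. There is $c_0\ge0$ such that, for all large $n$, every vector of $\pi^{H_n}$ which is fixed by $\exp(p^{n-c_0}L_1)$ and $\exp(p^{n-c_0}L_2)$ is fixed by $\exp(p^{n-1}L_0)$.
\end{lemma}

\begin{proof}
Let $I\subseteq\F_p[\g]$ be generated by the $\delta_Y-1$ with $Y\in\g_1\cup\g_2$. Frobenius maps $I$ onto itself, so the quotient seminorm on $\F_p[\g]/I$ is again its own spectral seminorm. Its spectrum consists of the $\xi$ in the support which are trivial on $\g_1\oplus\g_2$. For these, $\log[\xi]$ is upper triangular and nilpotent, so $\xi$ is trivial on $\g_0$. By the analogue of \eqref{eq:max}, $\delta_X-1$ has quotient seminorm zero for $X\in\g_0$.

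For $X$ in a basis of $p^{-1}L_0$ we can therefore write $\delta_X-1=\sum_l(\delta_{Y_l}-1)f_l+f$, with $Y_l\in\g_1\cup\g_2$ and $\nu(f)>N$. For large $n$ this gives
\[
(\exp(p^nX)-1)M\subseteq\sum_l(\exp(p^nY_l)-1)M+\m_\Lambda^{Np^n}M.
\]
Choose $c_0$ with all $Y_l\in p^{-c_0}L$, and dualise using \eqref{eq:sandwich}.
\end{proof}

The second consequence is a bound on the dimension. Let $C'\subseteq C$ be a complete algebraically closed subfield with nontrivial valuation. We say that an object over $C$ \emph{needs at most $m$ parameters} over $C'$ if it is defined over the completed algebraic closure of a subfield generated over $C'$ by $m$ elements.

\begin{lemma}\label{lem:params}
Let $m\ge0$ and let $\mathcal T$ be a torsion sheaf of length $m$ on $X_{C',K'}$. Over $C$, each element of $H^0(\mathcal T)$, of $H^0(\cO(m))$ or of $H^1(\cO(-m))$ needs at most $m$ parameters over $C'$. Base change from $C'$ to $C$ is injective on $H^1(\cO(-m))$.
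\end{lemma}

\begin{proof}
If $\mathcal T$ has length one, its sections over $C$ form an untilt $C^\sharp$, and each of them is $y^\sharp$ for some $y\in C$. In general, first descend the image of the section in a quotient of length one. Lift this image over the field obtained, subtract the lift, and use induction. The other assertions follow from the exact sequences
\[
0\to K'\to H^0(\cO(m))\to H^0(\mathcal T)\to0,\qquad 0\to K'\to H^0(\mathcal T)\to H^1(\cO(-m))\to0,
\]
attached to an effective divisor of degree $m$ over $C'$.
\end{proof}

\begin{lemma}\label{lem:3d}
A nilpotent element $\theta\in\g\otimes B_C^{\varphi=p}$ needs at most $3d$ parameters over $C'$.
\end{lemma}

\begin{proof}
Assume $\theta\ne0$, and view $\theta$ as a section of $\g\otimes_K\cO(d)$ on $X=X_{C,K}$. As $X_{C,E}$ is connected, $\mathrm{SU}(2,1)$ has relative rank one over the function field of $X$. By Jacobson--Morozov, $\theta$ lies generically in the nilradical of a Borel subalgebra. Since the flag variety is proper, we get a reduction $\mathcal E$ of the trivial bundle to the upper triangular subgroup, such that $\theta$ is a section of $\mathfrak u_{\mathcal E}(d)$, where $\mathfrak u=\g_1\oplus\g_2$.

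The torus bundle of $\mathcal E$ is a line subbundle $\mathcal L\subseteq\cO^3$ on $X_{C,E}$, of degree $-k\le0$. Its isomorphism class is defined over $C'$. There is an exact sequence
\[
0\to\cN_2\to\mathfrak u_{\mathcal E}\to\cN_1\to0.
\]
Here $\cN_1$ is the pushforward of $\mathcal L^2\otimes\bar{\mathcal L}^{-1}$, and $\cN_2$ is isomorphic to the norm of $\mathcal L$. Both have degree $-k$. Given $\mathcal L$, the bundle $\mathcal E$ is a torsor under a central extension of $\cN_1$ by $\cN_2$. Let $\epsilon\in H^1(\cN_1)$ be the image of its class, and let $x\in H^0(\cN_1(d))$ be the image of $\theta$.

If $\epsilon$ is defined over a subfield, it lifts to a torsor over that subfield, and two lifts differ by an element of $H^1(\cN_2)$. So once $\epsilon$ is defined, $\mathcal E$ needs at most $k$ further parameters.

\medskip\noindent\textbf{Case 1:} $k\le d$. By Lemma~\ref{lem:params} on $X_{C,E}$, the class $\epsilon$ needs at most $k$ parameters and $x$ needs at most $2d-k$. As $H^1(\cN_2(d))=0$, the section $x$ lifts over any field of definition of $(\mathcal E,x)$. The difference between $\theta$ and such a lift needs at most $d-k$ parameters. The total is $k+k+(2d-k)+(d-k)=3d$.

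\medskip\noindent\textbf{Case 2:} $k>d$. Now $H^0(\cN_2(d))=0$, so $x\ne0$ and $\theta$ is its only lift. Adjoin $2d-k$ parameters to define $x$. The map $[x,\cdot]\colon\cN_1\to\cN_2(d)$ is nonzero. Let $\mathcal Z$, $\mathcal I$, $\mathcal T$ be its kernel, image and cokernel, and let $l$ be the length of $\mathcal T$. The line bundle $\mathcal Z$ has degree $l-d$, which is negative because $H^0(\cN_1)=0$.

The obstruction to lifting $x$ is $\pm[x,\epsilon]\in H^1(\cN_2(d))$, and it vanishes. So the image of $\epsilon$ in $H^1(\mathcal I)$ comes from $H^0(\mathcal T)$, and needs at most $l$ parameters. Lift this image to $H^1(\cN_1)$ over the resulting field. The lift differs from $\epsilon$ by a class from $H^1(\mathcal Z)$, which needs at most $d-l$ parameters. Thus $(\mathcal E,x)$ needs at most $(2d-k)+d+k=3d$ parameters. By the injectivity in Lemma~\ref{lem:params}, $x$ already lifts over this field, and the lift is $\theta$.

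\medskip
In both cases $(\mathcal E,\theta)$ is defined over a field $C''$ generated by at most $3d$ parameters. The associated rank three bundle on $X_{C'',E}$ becomes trivial over $C$. By (F2) it is trivial, and has the same sections over $C''$ and $C$. So the trivialisation descends as well, and $\theta\in\g\otimes B_{C''}^{\varphi=p}$.
\end{proof}

\begin{prop}\label{prop:3d}
If $\pi$ is nilpotent, then $\GK\pi\le3d$.
\end{prop}

\begin{proof}
Let $D=\GK\pi$, which we may assume positive. After renumbering, $x_1,\dots,x_D$ are algebraically independent modulo a prime in the support of $\gr M$. Let $Q$ be a nonzero polynomial over $\F_p$ in $D$ variables, with lowest homogeneous part $Q_0$, and put $f_Q=Q(\delta_{X_1}-1,\dots,\delta_{X_D}-1)$. For large $n$ the symbol of $f_Q^{(n)}$ is $Q_0(x_1,\dots,x_D)^{p^n}$, which acts nontrivially on $\gr M$. Hence $\nu(f_Q)=\deg Q_0$.

By \eqref{eq:max}, the locus where $v(\xi(f_Q))=\deg Q_0$ is a nonempty compact subset of the spectrum. The locus for $QQ'$ lies in those for $Q$ and $Q'$. So some $\xi$ lies in all of them. For this $\xi$, the elements $y_i=\xi(X_i)-1$, $i\le D$, have valuation $1$, and the residues of $y_2/y_1,\dots,y_D/y_1$ are algebraically independent.

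Enlarge $C$ so that it contains an element $\varpi$ of irrational valuation, and let $C'$ be the completed algebraic closure of $\F_p(\varpi)$. By Lemma~\ref{lem:3d} and (F1), $\varpi$ and the $y_i$ lie in the completed algebraic closure $C''$ of a field of transcendence degree at most $3d+1$ over $\F_p$. By Abhyankar's inequality, the residual transcendence degree of $C''$ and the rational rank of its value group have sum at most $3d+1$. They are at least $D-1$ and $2$ respectively. So $D\le3d$.
\end{proof}

\section{Growth of invariants and finite length}\label{sec:growth}

\subsection{Interpolation}

Let $K'/\Q_p$ have degree $g$ and ring of integers $O$. Let $R=\F_p[\![O]\!]$, a power series ring in $g$ variables. Let $\cF$ be the $R$-module of functions $O\to R$ spanned by the functions $x\mapsto\delta_{xy}$, $y\in O$. It is a ring, and it is stable under translations.

\begin{prop}\label{prop:interp}
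Let $\varepsilon>0$. For every large integer $T$ there is a finite set $\Omega\subset O$, with $|\Omega|\ge p^{(1-\varepsilon)gT}$, such that every function $\Omega\to\m_R^{p^T}$ is the restriction of an element of $\cF$.
\end{prop}

\begin{proof}
Fix $m\ge1$, and let $\one$ be the characteristic function of $p^mO$.

\medskip\noindent\textbf{Step 1.} Let $\xi\colon R\to\cO_C$ be a homomorphism with $\min v(\xi(\m_R))=1$. We claim that for some $e\ge0$ there are $a\in C$ and an $\cO_C$-linear combination $f$ of the functions $x\mapsto\xi(\delta_{xy})$, $y\in O$, such that
\begin{equation}\label{eq:peak}
v(a)=3p^e,\qquad v(f(x)-a\one(x))\ge8p^e\quad\text{for all }x\in O.
\end{equation}

View $\xi$ as a character $K'\to1+\m_C$. Choose a basis $y_1,\dots,y_g$ of $O$. Continuous characters $\eta$ of $K'$ form a perfectoid open polydisc over $C$, with coordinates $z_i=\eta(y_i)-1$. Let $\mathrm{Spa}(S,S^+)$ be the closed polydisc $v(z_i)\ge1/4$.

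By (F3) and the trace form, characters of $K'$ are sections of $\cO(g)$ on the curve for $K'$. The nonzero section $\xi$ has a divisor $P_1+\dots+P_g$. The sections vanishing on this divisor are the characters $\xi(x\,\cdot)$, with $x\in\underline{K'}$. Among the sections vanishing on $P_1+\dots+P_{i-1}$, those vanishing on $P_1+\dots+P_i$ are cut out by one function on the untilt at $P_i$. Applying (F4) $g$ times, we find that
\[
S^+\to\mathcal C(O_1,\cO_C)
\]
is almost surjective. Here $O_1\supseteq O$ is the compact group of those $x\in K'$ for which $\xi(x\,\cdot)$ lies in the closed polydisc.

So there is a series $\sum c_\alpha z^\alpha\in S^+$, with $\alpha\in\Z[1/p]_{\ge0}^g$, whose restriction to $O$ is $a_1\one$ with $v(a_1)=1$. The numbers $v(c_\alpha)+|\alpha|/4$ are nonnegative and tend to infinity. On $O$ we have $v(z_i)\ge1$. Hence the terms with $|\alpha|>8$, and all but finitely many others, have valuation at least $6$ on $O$. Discard these terms and multiply by an element of valuation $2$. The resulting finite sum has coefficients in $\cO_C$, and satisfies \eqref{eq:peak} with $e=0$. Raising it to a large power $p^e$ makes its exponents integral, which proves the claim.

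\medskip\noindent\textbf{Step 2.} We claim that there are $s\ge1$ and an ideal $\bb\subseteq R$ of finite colength with the following property:
\begin{equation}\label{eq:globalpeak}
\text{for each $a\in\bb\m_R^s$ there is $f\in\bb\cF$ with $f\equiv a\one\pmod{\bb\m_R^{2s}}$ on $O$.}
\end{equation}

Given $s$, choose $m'\ge m$ with $p^{m'}\ge2s$. The functions $x\mapsto\delta_{xy}$ are $p^{m'}O$-periodic modulo $\m_R^{2s}$. So all the congruences below may be checked on a set of representatives for $O/p^{m'}O$. Let $P$ be the free $R$-module of functions on this set, and let $P_s$ be the sum of $\m_R^{2s}P$ and the image of $\cF$.

Consider the compact space of real semivaluations $v\ge0$ on $R$ with $v(\m_R)=1$. Let $\cO_v$ be the valuation ring of $v$. Call $v$ \emph{$s$-good} if $a\one\in P_s\cO_v$ for some $a\in\cO_v$ with $v(a)<s$. In terms of Fitting ideals this says
\[
v(\Fit(P/P_s))-v(\Fit(P/(P_s+R\one)))<s.
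\]
So the condition is open, and is unaffected by extending the valued field. By Step~1, each $v$ is $4p^e$-good for some $e$. Taking $p$th powers shows that an $s$-good $v$ is $ps$-good. By compactness, there is one $s$ for which every $v$ is $s$-good.

Let $\mathcal Y\to\mathrm{Spec}\,R$ be the normalised blow-up of $\Fit(P/P_s)$, and let $\mathcal J$ be the relatively ample invertible ideal generated by this Fitting ideal. By Cramer's rule, $P_s\cO_{\mathcal Y}$ is locally free. The elements of $\m_R^s\one$ are sections of it away from the closed fibre. By goodness, they are also sections at the points of codimension one in the closed fibre. By normality they are global sections. For $n$ large and $\bb=H^0(\mathcal Y,\mathcal J^n)\subseteq R$, Serre vanishing gives
\[
\bb P_s=H^0(\mathcal Y,\mathcal J^nP_s\cO_{\mathcal Y})\supseteq\bb\m_R^s\one.
\]
This is \eqref{eq:globalpeak}.

\medskip\noindent\textbf{Step 3.} We multiply such functions over many scales.

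Let $r\ge1$ and $Q=p^{mr}$. Let $\mathfrak B$ and $\mathfrak M$ be the ideals generated by the $Q$th powers of the elements of $\bb$ and of $\m_R^s$. Let $f(x)=\sum b_y\delta_{xy}$, with $b_y\in\bb$, be as in \eqref{eq:globalpeak}. For $0\le j<r$ define $f_j\in\cF$ by
\[
f_j(x)=\sum b_y^Q\,\delta_{p^{m(r-j)}xy},\qquad\text{so that}\qquad f_j(p^{mj}x)=f(x)^Q.
\]
Its values lie in $\mathfrak B$ on $O$, in $\mathfrak B\mathfrak M$ on $p^{mj}O$, and in $\mathfrak B\mathfrak M^2$ on $p^{mj}O\setminus p^{m(j+1)}O$. By Nakayama's lemma, the values $f_j(0)$ generate $\mathfrak B\mathfrak M$ as $f$ varies.

Consider the products which contain $2^{r-1-j}$ factors of the form $f_j$ for each $j$, with $f$ varying from factor to factor. Their values at $0$ generate $\mathfrak c=(\mathfrak B\mathfrak M)^{2^r-1}$. On $p^{mj}O\setminus p^{m(j+1)}O$ their values lie in $\mathfrak c\mathfrak M$, because
\[
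\sum_{i<j}2^{r-1-i}+2\cdot2^{r-1-j}=2^r.
\]
Let $\Omega$ be a set of representatives for $O/QO$. By translation and Nakayama's lemma, every function $\Omega\to\mathfrak c$ comes from $\cF$. Finally $|\Omega|=Q^g$ and $\mathfrak c\supseteq\m_R^{c_22^rQ}$, where $c_2$ does not depend on $r$. Choose $m$ with $2\le p^{\varepsilon m/2}$, and then the largest $r$ with $c_22^rQ\le p^T$.
\end{proof}

Taking products, the same statement holds for functions on $O^q$ spanned by $x\mapsto\delta_{x\cdot y}$, with $qg$ in place of $g$.

\subsection{Independence of translates}

The next lemma says that vectors on which $\g_c$ acts nontrivially have many independent translates. In its conditions, inequalities involving an index outside $[-2,2]$ are omitted.

\begin{lemma}\label{lem:spread}
There is a constant $\beta$ with the following property. Let $(b,c,r)$ be as in \eqref{eq:triples}, let $\varepsilon>0$, and let $T$ be an integer which is large in terms of $\varepsilon$. Suppose that $\ba,\ba'\in\Z^5$ and integers $u\ge0$ and $\ell$ satisfy
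\begin{align}
a_{c+kb}&\le\ell-T+ku&&\text{for $k=-1$ and all $k\ge1$,}\label{eq:c1}\\
a_{i+kb}&\le a'_i+ku&&\text{for all $i$ and all $k\ge0$.}\label{eq:c2}
\end{align}
Then, for all large $n$ and every admissible $\pi$,
\[
\dim\pi(\ba'+n)_{c,\ell-\beta+n}\ \ge\ p^{(1-\varepsilon)rT}\dim\pi(\ba+n)_{c,\ell+n}.
\]
\end{lemma}

\begin{proof}
For each $(U,Y,Z)$ of Lemma~\ref{lem:brackets}, scale the identifications so that the standard lattices $U_0,Y_0,Z_0$ lie in $L$. Choose $\beta_0$ such that the sum of the lattices $Z_0$ contains $p^{\beta_0}L_c$, and $\beta$ such that $p^{\beta-\beta_0-1}\ge2d$.

Put $V=\pi(\ba+n)$ and $V'=\pi(\ba'+n)$. By \eqref{eq:abelian}, for large $n$ a lattice containing all the elements below acts on both spaces. A vector fixed by each $p^{\ell-\beta_0}Z_0$ is fixed by $p^\ell L_c$. So we can choose $Z$ such that the subspace $V_0\subseteq V$ of vectors fixed by $p^{\ell-\beta_0}Z_0$ satisfies
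\[
\dim V/V_0\ge\tfrac12\dim\pi(\ba+n)_{c,\ell+n}.
\]

Let $z\in Z_0$ act through $p^{\ell-T}z$, and $y\in Y_0$ through $p^{\ell-T-u}y$. This makes $V$ and $V'$ into modules over $R[Y_0]$, where $R=\F_p[\![Z_0]\!]$. For $x\in U_0$ put $\gamma_x=\exp(-p^ux)\in H$. By \eqref{eq:c2} we have $\Ad(\gamma_x^{-1})L(\ba')\subseteq L(\ba)$, so $\gamma_xV\subseteq V'$. By \eqref{eq:c1} we have, modulo $L(\ba)$,
\[
\Ad(\gamma_x^{-1})p^{\ell-T}z\equiv p^{\ell-T}z,\qquad\Ad(\gamma_x^{-1})p^{\ell-T-u}y\equiv p^{\ell-T}[x,y].
\]
Hence, for $f\in R[Y_0]$ and $\mathsf v\in V$,
\begin{equation}\label{eq:commute}
f\gamma_x\mathsf v=\gamma_xf(x)\mathsf v,
\end{equation}
where $f(x)\in R$ is obtained by replacing each $\delta_y$ by $\delta_{[x,y]}$.

Put $T'=T-\beta_0-1$. Proposition~\ref{prop:interp}, applied with $\varepsilon/2$, gives $\Omega\subset U_0$ with $|\Omega|\ge2p^{(1-\varepsilon)rT}$ on which every $\m_R^{p^{T'}}$-valued function is of the form $x\mapsto f(x)$. Suppose that $\sum_{x\in\Omega}\gamma_x\mathsf v_x$ is fixed by $p^{\ell-\beta}L_c$, where $\mathsf v_x\in V$. It is then killed by the $p^{T-\beta}$th powers of the at most $2d$ generators of $\m_R$, hence by $\m_R^{p^{T'}}$. Apply \eqref{eq:commute} to functions supported at a single point of $\Omega$. This shows that each $\mathsf v_x$ is killed by $\m_R^{2p^{T'}}\supseteq\m_R^{p^{T-\beta_0}}$, so that $\mathsf v_x\in V_0$.

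Thus the kernel of the map
\[
V^{\oplus\Omega}\to\pi(\ba'+n)_{c,\ell-\beta+n},\qquad(\mathsf v_x)\mapsto\sum\gamma_x\mathsf v_x,
\]
lies in $V_0^{\oplus\Omega}$. The lemma follows.
\end{proof}

\subsection{Growth exponents}

\begin{definition}
A real number $\kappa>0$ is a \emph{growth exponent} of $\pi$ if there are nonzero $G$-subrepresentations $\sigma_k\subseteq\pi$, integers $n_k\to\infty$ and a constant $c_3$ such that
\[
\dim\sigma_k^{H_n}\le c_3\,p^{\kappa(n-n_k)}\dim\sigma_k^{H_{n_k}}\qquad\text{for all $k$ and all $n\ge0$.}
\]
\end{definition}

\begin{thm}\label{thm:gap}
If $\kappa$ is a growth exponent of a nilpotent representation, then $\kappa=2d$ or $\kappa\ge3d$.
\end{thm}

Fix $\pi,\kappa,\sigma_k,n_k$ as in the theorem. For $\ba\in\Z^5$ put
\[
h(\ba)=\sup_{m\in\Z}\ p^{-\kappa m}\limsup_{k\to\infty}\frac{\dim\sigma_k(\ba+m+n_k)}{\dim\sigma_k^{H_{n_k}}}.
\]
Define $h_c(\ba,\ell)$ in the same way, with $\sigma_k(\ba+m+n_k)_{c,\ell+m+n_k}$ in the numerator. Suppose that one of the dimensions involved is bounded by a positive linear combination of others, for all $\sigma_k$ and all large levels. Then the same bound holds for the corresponding values of $h$ and $h_c$.

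We have $1\le h(0)\le c_3$. Both functions are nondecreasing in $\ba$, and $h_c$ is nonincreasing in $\ell$. Shifting $m$ and conjugating by $t$ give
\begin{equation}\label{eq:shift}
\begin{aligned}
h(\ba+1)&=p^\kappa h(\ba),&h_c(\ba+1,\ell+1)&=p^\kappa h_c(\ba,\ell),\\
h(\ba+\bt)&=h(\ba),&h_c(\ba+\bt,\ell+c)&=h_c(\ba,\ell).
\end{aligned}
\end{equation}

We now keep only exponential rates. For $\ba\in\mathbb R^5$, with $a_c=0$ in the second formula, put
\begin{align*}
\lambda(\ba)&=\limsup_{J\to\infty}J^{-1}\log_ph(\lfloor J\ba\rfloor),\\
\lambda_c(\ba)&=\lim_{s\to0^+}\limsup_{J\to\infty}J^{-1}\log_ph_c(\lfloor J\ba\rfloor,\lfloor-Js\rfloor).
\end{align*}
Here $J$ is real, and $\lambda_c$ may be $-\infty$. By monotonicity and \eqref{eq:shift}, neither value changes if the arguments of $h$ and $h_c$ are altered by amounts bounded independently of $J$. So rounding can be ignored.

\begin{lemma}\label{lem:rules}
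The following hold.
\begin{enumerate}[(i)]
\item The function $\lambda$ is positively homogeneous. For $s\ge0$ we have $0\le\lambda(\ba+s\be_i)-\lambda(\ba)\le s\dim\g_i$. Reversing the order of the entries of $\ba$ does not change $\lambda(\ba)$.
\item Let $a_c=0$. Then $\lambda_c(\ba+\bt-c)=\lambda_c(\ba)-c\kappa$ and $\lambda_c(\ba)\le\lambda(\ba)$. If $\lambda(\ba-s\be_c)<\lambda(\ba)$ for all $s>0$, then $\lambda_c(\ba)=\lambda(\ba)$.
\item For $j,j',s\ge0$ and $0\le e\le\min(j/3,s/2)$,
\[
\lambda(-j,-s,0,0,-j')\le\lambda(-j+3e,0,0,0,-j'-e)-\kappa e.
\]
\item Let $(b,c,r)$ be as in \eqref{eq:triples}. Suppose that real $\ba,\ba'$ with $a_c=a'_c=0$, and real $u\ge0$, $T>0$, satisfy \eqref{eq:c1} and \eqref{eq:c2} with $\ell=0$. Then $\lambda_c(\ba')\ge\lambda_c(\ba)+rT$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Homogeneity is clear. If a finite $p$-group $\Gamma$ acts on an $\F_p$-vector space $V$, then $\dim V\le|\Gamma|\dim V^\Gamma$. With \eqref{eq:abelian} this gives the upper bound. The symmetry comes from $w$.

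(ii) Use \eqref{eq:shift} and the inequalities $h_c(\ba,\ell)\le h(\ba)\le h_c(\ba,\ell)+h(\ba+\ell\be_c)$, valid for $a_c=0$ and $\ell\le0$.

(iii) Let $\ba=(a_2,a_1,0,0,a_{-2})$ be integral, with $a_1,a_2\le-c_0$ and $a_{-2}\le0$. Lemma~\ref{lem:torus} applies to all the $\sigma_k\subseteq\pi$ at once. Together with \eqref{eq:shift}, it gives
\[
h(\ba)=h(\ba-\be_0)=p^{-\kappa}h(\ba-\be_0+\bt+1)=p^{-\kappa}h(\ba+(3,2,0,0,-1)).
\]
Apply this $Je+O(1)$ times, starting from $\lfloor J(-j,-s,0,0,-j')\rfloor$, and use monotonicity in $a_1$.

(iv) For small $s>0$, apply Lemma~\ref{lem:spread} to data within $O(1)$ of $J\ba$, $J\ba'$, $Ju$, with $\ell=\lfloor-Js\rfloor$ and with $J(T-s)-O(1)$ in place of $T$. Let $J\to\infty$, and then $s,\varepsilon\to0$.
\end{proof}

We shall apply (iv) in the five cases below, where $j>0$ and $j'\ge0$. In each row, \eqref{eq:c1} and \eqref{eq:c2} can be read off directly.
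\[
\begin{array}{c|c|c|c|c|c|c}
&(b,c)&u&T&\ba&\ba'&rT\\\hline
1&(2,2)&0&2&(0,-1,-2,-3,-4)&(0,-1,0,-1,0)&2d\\
2&(1,2)&0&1&(0,-1,0,-1,0)&(0,0,0,0,0)&2d\\
3&(-1,1)&j/2&j/2&(-j,0,0,0,-j')&(-j/2,0,0,0,-j')&dj/2\\
4&(2,1)&0&2&(-1,0,-1,-2,-3)&(-1,0,-1,0,-1)&2d\\
5&(1,1)&0&1&(-1,0,-1,0,-1)&(-1,0,0,0,0)&2d
\end{array}
\]

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Items (i)--(iv) refer to Lemma~\ref{lem:rules}.

\medskip\noindent\textbf{Step 1.} We show that $\kappa\ge2d$.

As $\g$ is simple, the $H$-conjugates of $\g_2$ span it. So there are $\gamma_1,\dots,\gamma_q\in H$ and an integer $s\ge0$ with $\sum_i\Ad(\gamma_i)p^{-s}L_2\supseteq p^{-1}L$. Since $H$ normalises each $H_n$, it follows that
\[
h(0)\le h(-1,\dots,-1)+q\,h_2(0,-s)=p^{-\kappa}h(0)+q\,h_2(0,-s).
\]
As $\kappa>0$, we get $h_2(0,-s)>0$, and so $\lambda_2(0)=0$. By (ii), $\lambda_2(0,-1,-2,-3,-4)=-2\kappa$. Rows 1 and 2 now give $0\ge-2\kappa+4d$.

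\medskip
From now on assume $\kappa>2d$. For $j,j'\ge0$ put
\[
\psi(j,j')=\lambda(-j,0,0,0,-j')+d(j+j').
\]
By (i), $\psi$ is nonnegative, continuous, homogeneous and symmetric. Let $\psi_0\ge0$ be its maximum on $j+j'=1$. Call $(j,j')$ \emph{extremal} if $j>0$ and $\psi(j,j')=\psi_0(j+j')$. Extremal pairs exist, by symmetry.

\medskip\noindent\textbf{Step 2.} We show that $\lambda_1(\ba)=\lambda(\ba)$ for $\ba=(-j,0,0,0,-j')$ with $(j,j')$ extremal.

Let $s>0$ and $e=\min(j/3,s/2)$. By (iii) and the definition of $\psi_0$,
\[
\lambda(\ba-s\be_1)\le(\psi_0-d)(j+j'-2e)-\kappa e=\lambda(\ba)-(\kappa-2d+2\psi_0)e<\lambda(\ba).
\]
So (ii) applies.

\medskip\noindent\textbf{Step 3.} We show that $\psi=0$.

For an extremal pair, Step~2 and row 3 give $\psi(j/2,j')\ge\psi(j,j')$. Hence $\psi_0(j/2+j')\ge\psi_0(j+j')$, which forces $\psi_0=0$.

\medskip\noindent\textbf{Step 4.} We show that $\kappa\ge3d$.

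By Step~3 the pair $(2,0)$ is extremal, so $\lambda_1(-2,0,0,0,0)=-2d$ by Step~2. By (ii),
\[
\lambda_1(-1,0,-1,-2,-3)=-2d-\kappa.
\]
Rows 4 and 5, together with Step~3, give
\[
-d=\lambda(-1,0,0,0,0)\ge-2d-\kappa+4d.\qedhere
\]
\end{proof}

\subsection{Finite length}

\begin{thm}\label{thm:fl}
A nilpotent representation $\pi$ of $G$ has finite length, and $\GK\pi\in\{0,2d,3d\}$.
\end{thm}

\begin{proof}
If $\GK\pi>0$, it is a growth exponent: take $\sigma_k=\pi$ and $n_k=k$. So the second assertion follows from Theorem~\ref{thm:gap} and Proposition~\ref{prop:3d}.

Suppose that $\pi$ has infinite length. It is artinian, because $\pi^\vee$ is noetherian. So it contains a strictly increasing chain of subrepresentations $\pi_k$, with union $\pi_\infty$. The dimension and multiplicity of $(\pi_\infty/\pi_k)^\vee$ form a lexicographically nonincreasing sequence. This sequence is constant from some $k_0$ on. Put
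\[
\sigma=\pi_\infty/\pi_{k_0},\qquad\sigma_k=\pi_k/\pi_{k_0}\quad(k>k_0),\qquad D=\GK\sigma.
\]
By additivity of multiplicities, $0\le\GK\sigma_k\le D-1$. The representation $\sigma$ is nilpotent, so $D\le3d$.

Let $\kappa=D-\frac12$. For each $k$, the quantity $p^{-\kappa n}\dim\sigma_k^{H_n}$ tends to $0$ as $n\to\infty$. Let $n_k$ be a value of $n$ at which it is maximal. For fixed $n$ we have $\sigma_k^{H_n}=\sigma^{H_n}$ when $k$ is large, and $p^{-\kappa n}\dim\sigma^{H_n}$ is unbounded. So the maxima tend to infinity. They are at most $\dim\sigma^{H_{n_k}}$, so $n_k\to\infty$.

Thus $\kappa$ is a growth exponent of $\sigma$, with $c_3=1$. It is less than $3d$ and is not an integer. This contradicts Theorem~\ref{thm:gap}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By Proposition~\ref{prop:nilp}, all nonzero subquotients of the representation are nilpotent. Apply Theorem~\ref{thm:fl}.
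\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:banach}]
Let $A$ be the ring of integers of the coefficient field, and let $\MM$ be the $A$-linear dual of the unit ball. It is finitely generated over $A[\![H]\!]$ and $p$-torsion-free. Its extension of scalars to the distribution algebra is dual to $\Pi^{\rm la}$ \cite[Theorem~7.1]{ST}. So the reduction of the unit ball satisfies (H). A strictly increasing chain of closed subrepresentations of $\Pi$ induces a strictly increasing chain in this reduction, which gives the last assertion.
\end{proof}

\section{Global results}\label{sec:global}

We return to the setting of the introduction. Let $\cO$ be the ring of integers of a finite extension of $\Q_p$ with residue field $\F$. We may enlarge $\cO$, so we assume that $\cO[1/p]$ contains all embeddings of $E$ and that $\m$ has residue field $\F$.

Let $S(U^v,\cO)$ be the module of continuous $\cO$-valued functions on the compact space $\mathbf G(F^+)\backslash\mathbf G(\mathbb A_{F^+}^\infty)/U^v$. Fix a finite set of places of $F^+$, containing those above $p$ and those where $U^v$ is not hyperspecial. Let $\T$ be the completed Hecke algebra generated by the spherical operators at the split places outside this set. Assume $\pi(\m)\ne0$, and put
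\[
A=\T_\m,\qquad\MM=\mathrm{Hom}_{\cO}(S(U^v,\cO)_\m,\cO).
\]
Then $\MM$ is $p$-torsion-free and $\MM/\m\MM=\pi(\m)^\vee$. A small enough compact open subgroup $U_v\subseteq\mathbf G(K)$ acts freely on the double coset space, with finitely many orbits. So $\MM$ is finitely generated and projective over $\cO[\![U_v]\!]$.

We use three known results.

\begin{enumerate}[(a)]
\item Each automorphic representation of $\mathbf G$ has an associated three-dimensional $p$-adic representation of $\mathrm{Gal}(\overline F/F)$, whose Frobenius characteristic polynomials are given by the Hecke eigenvalues. It is Hodge--Tate above $p$, and its weights are the coordinates of the infinitesimal character of the algebraic weight, up to a fixed normalisation. This follows from base change \cite{Ro} and \cite[Theorem~2.1.1]{BLGGT}. These representations interpolate to a three-dimensional determinant over $A$, and $A$ is noetherian, being a quotient of the universal deformation ring of a residual determinant \cite{Ch}.

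\item Given a continuous determinant of $\mathrm{Gal}(\overline E/E)$ over $A$ and an embedding of $E$ in $\cO[1/p]$, the coefficients of the corresponding Sen polynomials of its specialisations are interpolated by elements of $A^{\rig}$. This is the case of $\GL_3$ of the construction of Pa\v sk\=unas and Quast \cite{PQ}. It requires no irreducibility assumption.

\item Let $\mathbf H$ be a connected reductive group over $\Q_p$ which splits over $\cO[1/p]$, and let $U\subseteq\mathbf H(\Q_p)$ be compact open. Let $\MM$ be an $A[\![U]\!]$-module which is finitely generated and projective over $\cO[\![U]\!]$, and let $\chi\colon Z(\mathrm{Lie}\,\mathbf H)\to A^{\rig}$ be a homomorphism. For an irreducible algebraic representation $V$, let $A_V$ be the quotient of $A$ acting faithfully on $\mathrm{Hom}_U(V,\mathrm{Hom}^{\rm cont}_{\cO}(\MM,\cO[1/p]))$. Suppose that each $A_V$ is reduced, and that $\chi$ specialises to the infinitesimal character of $V$ at every closed point of $A_V[1/p]$. Then $Z(\mathrm{Lie}\,\mathbf H)$ acts through $\chi$ on the dual of $(A^{\rig}\widehat\otimes D(U))\otimes_{A[\![U]\!]}\MM$. This is the form in which \cite[Theorem~1.1]{DPS} is proved; see \S1.3 of \emph{loc.\ cit.}
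\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Take $\mathbf H=\mathrm{Res}_{K/\Q_p}\mathbf G_K$ and $U=U_v$. Extend each embedding of $K$ in $\cO[1/p]$ to $E$. This identifies $\mathrm{Lie}\,\mathbf H\otimes\cO[1/p]$ with $\mathfrak{gl}_3^{\,d}$. By the Harish-Chandra isomorphism, the Sen polynomials in (b) define a homomorphism $\chi$ as in (c).

The space on which $A_V$ acts consists of classical automorphic forms of fixed level, with weight given by $V$ at $v$ and trivial weight at the other places above $p$. The spherical Hecke operators act semisimply on it, so $A_V$ is reduced. By (a), $\chi$ has the required specialisations. Hence (c) applies.

It remains to pass from $\mathbf G(K)$ to $G$. At any finite level, the centre of $\mathbf G(\mathbb A_{F^+}^\infty)$ acts through a quotient of a ray class group of $F$, by the map $x\mapsto x/\bar x$ and Hilbert's Theorem~90. By the Chebotarev density theorem, each ray class contains infinitely many primes split over $F^+$. So the centre of $\mathbf G(K)$ acts on $\MM$ through $A$. The product of this centre with $H$ is open in $\mathbf G(K)$. Therefore $\MM$ is finitely generated over $A[\![H]\!]$, and the module in (c) is $(A^{\rig}\widehat\otimes D(H))\otimes_{A[\![H]\!]}\MM$.

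Thus $\pi(\m)|_G$ is admissible and satisfies (H), for the restriction of $\chi$ to $Z(\g)$ composed with the antipode. Theorem~\ref{thm:local} concludes the proof.
\end{proof}

\end{document}
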